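\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\title[Brill--Noether general Fano varieties]{Brill--Noether general Fano varieties\\ in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\GL}{GL}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
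\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
Let $X$ be a variety of dimension at least three with canonical curve sections of genus $g\geq 7$ which is not a cone. In every characteristic, and with no assumption on the singularities, we prove that $X$ is a linear section of a Mukai variety if and only if its Weil divisors satisfy the Brill--Noether inequality. In particular, this inequality forces $g\leq 12$ and $g\neq 11$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

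Over the complex numbers, the genus $g$ of a smooth prime Fano threefold satisfies $g\leq 12$ and $g\neq 11$ \cite{IP99}. Mukai found that for $g\geq 7$ these threefolds are linear sections of a short list of varieties \cite{Muk89}. Bayer, Kuznetsov and Macr\`i gave a complete proof in characteristic zero, which allows factorial terminal singularities \cite{BKM26b}. In positive characteristic, Kanemitsu and Tanaka completed the description of smooth prime Fano threefolds \cite[Theorem 1.2]{KT26}.

These theorems impose conditions on the class group and on the singularities which a linear section of a Mukai variety need not satisfy. The purpose of this article is to replace them by one condition which is both necessary and sufficient.

\begin{dfn}\label{d main}
A \emph{variety of genus $g$} is a non-degenerate $n$-dimensional variety $X\subset\P^{g+n-2}$ whose general curve section is a smooth canonically embedded curve of genus $g$. Such a variety is normal (Lemma \ref{l acm}). We call it \emph{Brill--Noether general}, or \emph{BN-general}, if
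\[
h^0(X,A)\,h^0(X,B)\leq g
\]
whenever the hyperplane class is a sum $A+B$ of Weil divisors with $h^0(A),h^0(B)\geq 2$.
\end{dfn}

For a curve, this says that there is no linear series with negative Brill--Noether number. Our main result is as follows.

\begin{thm}\label{t main}
Let $k$ be an algebraically closed field of any characteristic. Let $X$ be a variety over $k$ of genus $g\geq 6$ and dimension $n\geq 2$ which is not a cone. If $n=2$, assume that $g\leq 10$ or $g=12$. Then the following are equivalent.
\begin{enumerate}
\item $X$ is BN-general.
\item Some smooth curve section of $X$ is BN-general.
\item One of the following holds.
\begin{enumerate}
\item $g=6$, and the ideal of $X$ is generated by the five Pfaffians of an alternating $5\times5$ matrix of linear forms and one further quadric.
\item $g\in\{7,8,9,10,12\}$, and $X$ is a linear section of a Mukai variety $\Sigma_g$.
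\end{enumerate}
\end{enumerate}
\end{thm}

\begin{dfn}
The \emph{Mukai varieties} $\Sigma_7,\Sigma_8,\Sigma_9,\Sigma_{10}$ are the spinor tenfold in $\P^{15}$, the Grassmannian $\Gr(6,2)\subset\P^{14}$, the Lagrangian Grassmannian $\mathrm{LG}(6,3)\subset\P^{13}$, and the adjoint variety $G_2/P\subset\P^{13}$.

Let $\dim V=7$. A three-dimensional subspace $\fn\subset\wedge^2V$ is a \emph{non-degenerate net} if all its nonzero members have rank $6$. Let $\Sigma(\fn)\subset\Gr(V,3)$ be the scheme of quotients $V\to Q$ such that $\fn$ maps to zero in $\wedge^2Q$. In this article, a Mukai variety $\Sigma_{12}\subset\P^{13}$ is a \emph{smooth} threefold $\Sigma(\fn)$ in its anticanonical embedding.
\end{dfn}

\begin{cor}\label{c main}
Let $X\subset\P^{g+1}$ be a non-degenerate normal threefold of degree $2g-2\geq 10$ which is not a cone, and such that $-K_X$ is the hyperplane class. Assume that $-K_X$ is not a sum of two Weil divisors with $h^0\geq 2$, for instance that $\Cl X=\Z K_X$. Then $X$ is as in Theorem \ref{t main}(3). In particular, $g\leq 12$ and $g\neq 11$, the threefold $X$ is a local complete intersection if $g\geq 7$, and it is smooth if $g=12$.
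\end{cor}

A smooth prime Fano threefold of genus $g\geq 6$ is anticanonically embedded in $\P^{g+1}$ \cite[Theorem 1.1, Corollary 4.5]{Tan23}, so Corollary \ref{c main} contains \cite[Theorem 1.2]{KT26}. The case $n=2$ of Theorem \ref{t main} includes the statement for K3 surfaces left open in \cite[Remark 1.5]{KT26}, as well as surfaces with non-rational singularities. The projective embedding is part of our hypothesis: we do not prove that $-K_X$ is very ample on an abstract singular Fano threefold.

\subsection{Overview of the proof}
There are four steps.

(i) \emph{BN-generality passes to linear sections} (Theorem \ref{t BN}). A decomposition on a hyperplane section gives a sheaf on $X$ with many sections. A dimension count misses the required inequality by one, and a Chern class identity on a Schubert variety excludes the remaining value.

(ii) \emph{Curves} (Subsection \ref{ss curves}). For $g\in\{8,9,10,12\}$, a Mukai bundle realises a BN-general curve as a linear section. Schubert avoidance fails here, and the same identity takes its place. We also show that the bundle is unique.

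(iii) \emph{Surfaces} (Subsection \ref{ss surfaces}). A BN-general surface of genus at least $8$ which is not a cone has only points of multiplicity at most $5$. Using this, we construct a Mukai sheaf on it. The embeddings of the surface sections of $X$ through a fixed curve then glue to a linear map. The cases $g=6,7$ are treated by deforming equations (Section \ref{s 67}).

(iv) \emph{The genus bound} (Section \ref{s bound}). We project a threefold from a general tangent space, or from a general line if lines cover it, and show that the image cannot lie in a Mukai variety.

\subsection{Earlier work}
In characteristic zero, Mukai announced the linear section theorem for BN-general K3 surfaces and for BN-general Fano threefolds with mild singularities \cite[Theorems 4.7, 5.5 and 6.5]{Muk02}. These statements are listed as open in \cite{BKM26b}. Special cases of Theorem \ref{t BN} are due to Lazarsfeld \cite{Laz86}, to Shatova for K3 surfaces \cite{Sha26} (see also \cite{Hab26}), and to Tanaka for smooth prime Fano threefolds \cite[Theorem 1.3]{Tan26}.

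Several tools are borrowed. The estimate in Lemma \ref{l filt} is that of Paranjape and Ramanan \cite{PR88}. The elementary transforms and extension classes come from \cite{Laz86}, \cite{Voi92} and \cite{BKM26a}. The use of Schubert divisors, including Lemma \ref{l schubert}(1), and the counts which produce bivectors and trivectors follow \cite{Muk10}, \cite{BKM26b} and \cite{KT26}. The description of ruled surfaces in Proposition \ref{p mult}(1) goes back to Epema \cite{Epe83}. Bounding the genus by projection from a tangent space is Mukai's idea (see the sketch in \cite{ABR02}).

\section{Preliminaries}

\subsection{Notation}\label{ss notation}
\begin{enumerate}
\item We work over an algebraically closed field $k$. Divisors are Weil divisors, $H$ is the hyperplane class, and degrees are taken with respect to $H$. Linear sections are scheme-theoretic and of the expected dimension.
\item $\P(W)$ is the space of lines in $W$. For $X\subset\P(W)$, we write $\wh X$ for the affine cone, $\la X\ra$ for the linear span, $T_xX$ for the embedded tangent space, and $\wh T_xX$ for the cone over it.
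\item $\Gr(V,r)$ parametrises quotients and $\Gr(r,V)$ parametrises subspaces. The universal sequence on $\Gr(V,r)$ is $0\to\cK\to V\otimes\cO\to\cQ\to0$.
\item For a smooth curve $C$ of genus $g$, let $W_C(r,s)$ be the scheme of line bundles with $\chi=r-s$ and $h^0\geq r$. If $rs\leq g$, then it is non-empty and its components have dimension at least $g-rs$. If its dimension is $g-rs$, then its class is a positive multiple of $\theta^{rs}$ \cite{KL74}.
\item The dualising sheaf of an integral Gorenstein curve of positive arithmetic genus is globally generated. If the canonical map is birational, then it is a closed immersion (Rosenlicht, see \cite{KM09}).
\end{enumerate}

\subsection{Varieties with canonical curve sections}

\begin{lem}\label{l acm}
Let $X$ be an $n$-dimensional variety of genus $g$, and let $C$ be a smooth curve section.
\begin{enumerate}
\item $X$ is normal and arithmetically Gorenstein, with $K_X\sim(2-n)H$. Every linear section containing $C$ is a variety of genus $g$.
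\item If $g\geq5$ and $C$ is BN-general, then the ideal of $X$ is generated by quadrics.
\item If $\deg D<2g-2$, then $H^0(X,D)\to H^0(C,D|_C)$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
Set $R_X:=\bigoplus_m H^0(\cO_X(m))$, and let $Y=\{t=0\}$ be a general hyperplane section. By Noether's theorem and induction, $R_Y$ is a Gorenstein quotient of the polynomial ring. Since $R_X/t\subset R_Y$, we get $R_X/t=R_Y$, and $R_X$ is also such a quotient. A linear section containing $C$ is smooth in codimension one, hence normal. This proves (1), and (2) follows from Petri's theorem \cite{SD73}. Cutting by general hyperplanes through $C$ shows that an effective divisor containing $C$ has degree at least $2g-2$. This gives (3).
\end{proof}

Let $S$ be a surface of genus $g$, with minimal resolution $\pi\colon\wt S\to S$. Then $K_{\wt S}=-\Delta$ for an effective exceptional divisor $\Delta$. If $\Delta=0$, then $\wt S$ is a K3 surface, and we set $q(S):=0$. Otherwise $\wt S$ is birationally ruled over a curve, whose genus we denote by $q(S)$. In this case the Leray spectral sequence gives
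\begin{equation}\label{e pg}
\operatorname{length}R^1\pi_*\cO_{\wt S}=q(S)+1.
\end{equation}

\begin{lem}\label{l cone}
\begin{enumerate}
\item If a variety $X$ of genus $g$ is an intersection of quadrics and is not a cone, then its general hyperplane section is not a cone.
\item A surface $S$ of genus $g$ which is covered by lines is a cone.
\end{enumerate}
\end{lem}

\begin{proof}
If $X\cap h$ has vertex $v$, then $h\subset T_vX$. If $T_vX$ were the whole space, then all quadrics through $X$ would be cones with vertex $v$. Hence $h=T_vX$, and $h$ is not general. For (2), the strict transform $\ell$ of a general line satisfies $\Delta\cdot\ell=\ell^2+2>0$. Thus the general line passes through a fixed singular point.
\end{proof}

\begin{lem}\label{l smooth}
Let $\varphi\colon Y\to X\subset\P^N$ be a birational morphism from a normal Cohen--Macaulay projective variety. Let $C$ be the preimage of a general curve section. Then $C$ is integral. If $\varphi|_C$ is a closed immersion, then $C$ is smooth and is isomorphic to that curve section.
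\end{lem}

\begin{proof}
The first claim is Bertini's theorem. In the second case, the fibres over $\varphi(C)$ are reduced points, so $\varphi$ is an isomorphism near $C$. Hence $X$ is smooth in codimension one, and its general curve section is smooth.
\end{proof}

\subsection{Mukai varieties}\label{ss mukai}
For $g=6,8,9,10,12$, we fix the factorisations $g=rs$ with
\begin{equation}\label{e rs}
(r,s)=(2,3),\ (2,4),\ (3,3),\ (2,5),\ (3,4).
\end{equation}
Let $\dim V=r+s$. The following facts are in \cite[Sections 4--6]{KT26}; see \cite{BKM26b} for characteristic zero.

The variety $\Sigma_9\subset\Gr(V,3)$ is the zero locus of a bivector of rank $6$, viewed as a section of $\wedge^2\cQ$. The variety $\Sigma_{10}\subset\Gr(V,2)$ is the zero locus of a non-degenerate trivector $\tau\in\wedge^3V\simeq\wedge^4V^\vee$, viewed as a section of $\wedge^4\cK^\vee\simeq\cK(1)$. For any trivector, this zero locus is cut out by its contractions, which lie in $\wedge^2V$. In both cases the degenerate forms make up a hypersurface. The bivectors of rank at most $4$ have codimension $3$ in $\wedge^2k^7$.

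For $7\leq g\leq10$, $\Sigma_g$ is a variety of genus $g$ with class group $\Z H$, so it is BN-general. By the Chevalley formula, $H^2$ is divisible by $2$ on $\Sigma_9$ and by $3$ on $\Sigma_{10}$.

\section{Genus-free results}

\subsection{Movable divisors}
Set $\beta_g(a):=g-1+a-g/a$. This is increasing in $a$, and $\beta_g(2)=g/2+1$.

\begin{lem}\label{l degree}
Let $X$ be a variety of genus $g$, and let $D$ be a divisor with $\deg D<2g-2$.
\begin{enumerate}
\item If $D$ is prime, then $h^0(H-D)=h^0(K_C-D|_C)$ for a general curve section $C$.
\item Assume that $a:=h^0(D)\geq2$ and that $|D|$ has no fixed component. Then a general member is reduced. Moreover, either $h^0(H-D)\geq g-1+a-\deg D$, or $a\geq3$ and $D\sim(a-1)F$ with $h^0(F)=2$.
\item If $X$ is BN-general and $h^0(D)\geq a\geq2$, then $\deg D\geq\beta_g(a)$.
\end{enumerate}
\end{lem}

\begin{proof}
For a reduced connected $Z\subset\P^N$ of positive dimension, $H^0(\mathcal I_Z)=H^1(\mathcal I_Z)=0$. Thus the linear equations of $Z$ restrict bijectively to those of a general hyperplane section. This proves (1), and the same formula for every reduced $D$ whose general linear sections of positive dimension are connected.

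Let us show (2). If a ratio of two sections is a $p$-th power in characteristic $p$, then its $p$-th root is again such a ratio, because $|D|$ is complete. Hence some ratio has nonzero differential, and a general member $D$ is reduced. If $\dim X=1$ or $D$ is prime, then we conclude by (1), Lemma \ref{l acm}(3) and Riemann--Roch. Otherwise, $|D|$ is composed with a pencil $X\dashrightarrow\Gamma$ with integral general fibre $F$. If $\Gamma\simeq\P^1$, then $D\sim(a-1)F$. If $\Gamma$ is irrational, then the pencil is not a morphism on a general surface section $S$, since $H^1(\cO_S)=0$. Hence all general fibres contain a common subvariety of codimension two in $X$, and the formula of (1) applies to $D$.

For (3), we may replace $D$ by its moving part and $a$ by $h^0(D)$, which is at most $g$. Then $h^0(H-D)\leq g/a$, and (2) gives either the claim or $\deg D\geq(a-1)\beta_g(2)\geq\beta_g(a)$.
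\end{proof}

\subsection{Sheaves with many sections}

\begin{dfn}
An \emph{admissible pair} $(E,V)$ of type $(r,s)$ on $X$ consists of a reflexive sheaf $E$ of rank $r$ with $H^0(E^\vee)=0$, and a subspace $V\subset H^0(E)$ of dimension $r+s$ which generates $E$ in codimension one. Note that $s\geq1$. For $F\subset E$, set $V_F:=V\cap H^0(F)$. We call $F$ \emph{critical} if it is minimal among the saturated subsheaves with $\dim V_F>\rank F$.
\end{dfn}

\begin{lem}\label{l filt}
Let $(E,V)$ be admissible of type $(r,s)$, and let $F$ be critical. Then $\det E=D_1+\dots+D_\ell$, $r=\sum a_i$ and $s=\sum b_i$, where $a_i,b_i\geq1$ and $h^0(D_i)\geq a_ib_i+1$. Here $D_1=\det F$, $a_1=\rank F$ and $a_1+b_1=\dim V_F$.
\end{lem}

\begin{proof}
By minimality, any $a_1$ independent elements of $V_F$ generate $F$ generically. Thus $\wedge^{a_1}V_F\to H^0(\det F)$ defines a finite morphism from $\Gr(a_1,V_F)$, and $h^0(\det F)\geq a_1b_1+1$. If $F\neq E$, then we repeat the argument for the admissible pair $((E/F)^{\vee\vee},V/V_F)$.
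\end{proof}

\begin{prop}\label{p types}
Let $X$ be BN-general, and let $(E,V)$ be admissible of type $(r,s)$ with $\det E=H$ and $rs\geq g$. Suppose that $F\neq E$ is critical. Then $rs=g$, and $H=A+B$ with $h^0(A)=r$ and $h^0(B)=s$. Moreover, one of the following holds:
\begin{itemize}
\item[$(+)$] $\rank F=r-1$, $\dim V_F=r$ and $\det F=A$;
\item[$(-)$] $\rank F=1$, $\dim V_F=s$ and $\det F=B$.
\end{itemize}
If $\dim X\leq2$, then $rs\leq g$ for every admissible pair with determinant $H$.
\end{prop}

\begin{proof}
Apply Lemma \ref{l filt}. As $\deg D_i\geq g/2+1$, we have $\ell\leq3$. Suppose that $\ell=3$. Set $m_i:=a_ib_i$ and $m:=\sum m_i$. The inequality $2g-2\geq\sum\beta_g(m_i+1)$ gives
\[
m+2\leq g\Big(\sum\frac1{m_i+1}-1\Big)\leq\frac g{\max m_i+1}\leq\frac{3g}{m+3}.
\]
Since $r+s\leq m+3$, we get $rs\leq(m+3)^2/4<(m+2)(m+3)/3\leq g$, which is absurd. Hence $\ell=2$, and the first assertions follow from
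\[
g\geq h^0(D_1)h^0(D_2)\geq(a_1b_1+1)(a_2b_2+1)=rs+(a_1b_2-1)(a_2b_1-1).
\]
If $E$ itself is critical, then $rs+1\leq h^0(H)$. This gives the last assertion.
\end{proof}

\begin{lem}\label{l LM}
Let $\dim X\geq2$ and let $Y$ be an integral hyperplane section. Let $F$ be a torsion-free sheaf of rank one on $Y$, generated by an $r$-dimensional subspace $U\subset H^0(F)$. Assume that $s:=\dim\Hom(F,\cO_Y(H))\geq1$. Then $E:=\Ker(U\otimes\cO_X\to F)^\vee$ has determinant $H$, and $(E,H^0(E))$ is admissible of type $(r,s)$.
\end{lem}

\begin{proof}
The kernel is reflexive and has no sections. The rest follows from $H^1(\cO_X)=0$ and the sequence $0\to U^\vee\otimes\cO_X\to E\to\mathcal Hom(F,\cO_Y(H))\to0$.
\end{proof}

\subsection{Schubert divisors}
Let $r,s\geq2$ and $\dim V=r+s$. Let $\Lambda$ be a linear subspace of the Pl\"ucker space of $G:=\Gr(V,r)$, and let $\lambda\colon\wedge^rV\to H^0(\cO_\Lambda(1))$ be the restriction map. For $x\in G\cap\Lambda$, set
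\[
N_x:=\lambda(\wedge^2\cK_x\wedge\wedge^{r-2}V),\qquad
\Omega_x:=\{U\in\Gr(r,V)\mid\dim(U\cap\cK_x)\geq2\}.
\]
Then $N_x$ is the space of linear equations of $T_x(G\cap\Lambda)$ in $\Lambda$, and $\dim\Omega_x=rs-4$. We consider the condition
\[
(\star)_x\qquad\lambda(\wedge^rU)\neq0\ \text{ for every }U\in\Omega_x.
\]
Let $d_\mu$ be the degree of the Schubert class $\sigma_\mu$ on $\Gr(r,V)$.

\begin{lem}\label{l schubert}
\begin{enumerate}
\item If $(\star)_x$ holds, then $\dim N_x\geq rs-3$.
\item Let $Z\subset G\cap\Lambda$ be a smooth projective variety. Assume that $(\star)_x$ holds and $\dim N_x=rs-3$ for all $x\in Z$, so that the $N_x$ form a bundle $N$. If $Z$ is a curve, then
\begin{equation}\label{e c1}
\deg N=-\frac{4(rs-3)}{rs}\deg Z.
\end{equation}
If $Z$ is a surface and $c:=c_2(\cQ|_Z)$, then
\begin{equation}\label{e c2}
(H^2-c)d_{11}+cd_2+(c_1(N)\cdot H)d_{21}+c_2(N)d_{22}=0.
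\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
The map $\Omega_x\to\P(N_x)$ is a finite morphism, which gives (1). By the Porteous formula \cite[Theorem 14.4]{Ful98}, the union $\Omega\subset Z\times\Gr(r,V)$ of the $\Omega_x$ has class
$\sigma_{22}+H\sigma_{21}+(H^2-c)\sigma_{11}+c\sigma_2$.
The map $\lambda$ gives a nowhere vanishing section of $N\boxtimes\cO(1)$ on $\Omega$. Hence
\[
(\sigma_1^{rs-3}+c_1(N)\sigma_1^{rs-4}+c_2(N)\sigma_1^{rs-5})\cdot[\Omega]=0.
\]
For a curve this is \eqref{e c1}, since $d_{21}/d_{22}=4(rs-3)/rs$ by the hook length formula. For a surface, we multiply by $\sigma_1$ to get \eqref{e c2}.
\end{proof}

\begin{thm}\label{t BN}
Let $X$ be a variety of genus $g$, and let $C$ be a smooth curve section. Then $X$ is BN-general if and only if $C$ is.
\end{thm}

\begin{proof}
If $C$ is BN-general, then so is $X$ by Lemma \ref{l acm}(3). Assume that $X$ is BN-general of dimension $n\geq2$. It is enough to show that a hyperplane section $Y\supset C$ is BN-general. Suppose not. Take a decomposition $H|_Y=A+B$ with $2\leq r:=h^0(A)\leq s:=h^0(B)$ and $rs$ maximal, so that $rs>g$. We may assume that $|A|$ has no fixed component.

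Lemma \ref{l LM}, applied to the subsheaf generated by $H^0(A)$, gives an admissible pair $(E,V)$ of type $(r,s)$. By Proposition \ref{p types}, $E$ is critical. Let $X'$ be the closure of the image of $X\dashrightarrow G$, and set $\Lambda:=\la X'\ra$. Then $\lambda(\wedge^rU)\neq0$ for all $U\in\Gr(r,V)$, and so $\dim\Lambda\geq rs$. The map $X\dashrightarrow\Lambda$ is the projection from some $\P^{e-1}$, where $e\geq0$. For $x\in X'$, Lemma \ref{l schubert}(1) gives
\[
n-e\leq\dim X'\leq\dim T_xX'\leq(g+n-2-e)-(rs-3).
\]
Hence $rs=g+1$ and equality holds throughout. Thus $X'$ is smooth of dimension at least three, $N$ is its conormal bundle twisted by $H$, and $X$ is $X'$ or a cone over it.

A general surface section of $X$ is therefore a smooth K3 surface, isomorphic to a section of $X'$. On it, $c_1(N)=-3H$, $c_2(N)=6H^2-24$ and $c=\deg A$. Now \eqref{e c1} gives $rs=12$, so $g=11$, and \eqref{e c2} becomes $(20-c)d_{11}+cd_2=84d_{22}$. We obtain the following table.
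\[
\begin{array}{c|ccc|cc}
(r,s)&d_{11}&d_2&d_{22}&c&\deg B\\\hline
(3,4)&210&252&56&12&8\\
(2,6)&42&90&14&7&13
\end{array}
\]
Apply Lemma \ref{l degree}(2) to the moving part $B_0$ of $B$. If $B_0\sim(s-1)F$, then $\deg F\leq2$ and $C$ is hyperelliptic, which is absurd. Hence $h^0(H-B_0)\geq10+s-\deg B>r$. This contradicts the maximality of $rs$.
\end{proof}

\subsection{Extension of linear maps}
Let $X\subset\P(L\oplus T)$ be a variety of genus $g$ such that $C=X\cap\P(L)$ is a smooth curve section. For $0\neq t\in T$, set $S_t:=X\cap\P(L\oplus kt)$.

\begin{lem}\label{l extend}
Let $\Sigma\subset\P(W)$ be a smooth variety. Let $\iota\colon L\to W$ be a linear map which induces a morphism $C\to\Sigma$ such that
\begin{equation}\label{e tangent}
\textstyle\bigcap_{x\in C}\wh T_{\iota(x)}\Sigma=0.
\end{equation}
Assume that, for $t$ in a dense subset of $T$, $\iota$ extends to a linear map $\iota_t\colon L\oplus kt\to W$ with $\iota_t(\wh S_t)\subset\wh\Sigma$.
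\begin{enumerate}
\item $\iota$ extends to a linear map $\psi\colon L\oplus T\to W$ with $\psi(\wh X)\subset\wh\Sigma$.
\item If $\iota$ realises $C$ as a linear section of a variety $\Sigma$ of genus $g$, and $X$ is not a cone, then $\psi$ realises $X$ as a linear section of $\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
For $x\in C$, the projection $\wh T_xX\to T$ is surjective with kernel $\wh T_xC$. Consider the pairs $(t,w)\in T\oplus W$ such that $\iota(l)+w\in\wh T_{\iota(x)}\Sigma$ whenever $x\in C$, $l\in L$ and $l+t\in\wh T_xX$. They form a linear subspace, which contains every $(t,\iota_t(t))$ and meets $W$ trivially by \eqref{e tangent}. So it is the graph of a linear map $T\to W$. This map defines $\psi$, and $\psi$ sends a dense subset of $\wh X$ into $\wh\Sigma$.

In (2), the pull-backs of the equations of $\Sigma$ generate the ideal of $C$ in $\P(L)$. By Nakayama's lemma they generate the ideal of $X$. As $X$ is not a cone, $\psi$ is injective.
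\end{proof}

\subsection{Singularities of surfaces}

\begin{prop}\label{p mult}
Let $S$ be a BN-general surface of genus $g\geq8$ which is not a cone.
\begin{enumerate}
\item If $q(S)\geq2$, then $g\leq10$ and $\dim T_yS\leq3$ for all $y\in S$.
\item Assume that $q(S)\leq1$, and let $y\in S$ have multiplicity $\mu\geq3$. Then $\dim T_yS\leq\mu\leq5$. A general hyperplane section $C_y$ through $y$ is integral and smooth outside $y$, and its normalisation $C'$ has genus $g-\mu$.
\end{enumerate}
\end{prop}

\begin{proof}
Let us show (1). Let $f$ be a fibre of the ruling $\wt S\to\Gamma$. Set $q:=q(S)$ and $d:=H\cdot f$. We have $d\geq2$ by Lemma \ref{l cone}. By adjunction, a component of $\Delta$ of multiplicity one has arithmetic genus at most one. As $\Delta\cdot f=2$, the horizontal part of $\Delta$ is $2\Gamma_0$ for a section $\Gamma_0$.

Contract $(-1)$-curves disjoint from $\Gamma_0$ to reach a $\P^1$-bundle. Let $E_i$ be the total transforms of the exceptional curves, and set $\epsilon:=-\Gamma_0^2$. Since $H\cdot\Gamma_0=0$, we have
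\[
H\equiv d(\Gamma_0+\epsilon f)-\textstyle\sum m_iE_i,\qquad
K_{\wt S}\equiv-2\Gamma_0+(2q-2-\epsilon)f+\sum E_i.
\]
The effective classes $E_i$ and $f-E_i$ are $K_{\wt S}$-negative, so $\pi$ does not contract them. Thus $0<m_i<d$. The equality $H\cdot K_{\wt S}=0$ gives $2g-2=d^2(2q-2)+\sum m_i(d-m_i)$. Pulling back a pencil of minimal degree from $\Gamma$, we get
\[
d^2(q-1)+1\leq g\leq2d(\lceil q/2\rceil+1)-2.
\]
Hence $(d,q,g)$ is $(3,2,10)$, $(2,3,9)$ or $(2,3,10)$. In the last case, the pull-back of $K_\Gamma$ contradicts Lemma \ref{l degree}(3). In the other two cases there is no $E_i$, and $\Gamma$ is not hyperelliptic if $q=3$. The only singular point of $S$ is then the image of $\Gamma_0$, whose conormal bundle is $K_\Gamma$. Filter its local ring by the order along $\Gamma_0$. As $H^1(jK_\Gamma)=0$ for $j\geq2$, the graded ring is the canonical ring of $\Gamma$, which has three generators. Thus (1) holds.

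Let us show (2). The inequality $\dim T_yS\leq\mu$ holds because $S$ is Gorenstein and $\mu\geq3$. Since $S$ is an intersection of quadrics, the projection from $y$ is injective and unramified outside the finitely many lines through $y$. Hence $C_y$ is integral and smooth outside $y$.

Take a resolution $\rho\colon S'\to S$ with $\fm_y\cO_{S'}=\cO(-Z)$. Let $C'$ be the strict transform of $C_y$, and let $g'$ be its arithmetic genus. Adjunction gives $g'=g-\mu+\chi(\cO_Z)$. The module $(R^1\rho_*\cO_{S'})_y$ is dual to the cyclic module $(\omega_S/\rho_*\omega_{S'})_y$, and has length at most two by \eqref{e pg}. Its quotient $H^1(\cO_Z)$ is killed by $\fm_y$, so $h^1(\cO_Z)\leq1$ and $g'\geq g-\mu$.

On the other hand, $\fm_y\cO_{C'}$ has colength $\mu$, so $g-g'\geq\mu-1$. In case of equality, $\fm_y$ would be the conductor of $C'\to C_y$. As $C_y$ is Gorenstein, this would force $g-g'=1$, that is, $\mu=2$. Hence $g'=g-\mu$. Now $(H-Z)|_{C'}$ has degree $2g'-2+\mu$. It is very ample with $g-1$ sections, all of which come from $S$. By Lemma \ref{l smooth}, $C'$ is smooth.

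Take a line bundle $A'$ on $C'$ and a subspace $U\subset H^0(A')$ of dimension $r$. Let $F_U\subset A'$ be the $\cO_{C_y}$-submodule generated by $U$. At $y$ it is contained in $U+\fm_yA'$, so its colength is at least $\mu-r$. Together with Lemma \ref{l LM} and Proposition \ref{p types}, this gives
\begin{equation}\label{e FU}
\mu-\chi(A')\leq h^1(F_U)\leq g/r.
\end{equation}
For $r=2$ and $A'\in W_{C'}(2,\lfloor g'/2\rfloor)$, we get $2\mu-4+(g-\mu-1)\leq g$, that is, $\mu\leq5$.
\end{proof}

\section{The threefolds $\Sigma(\fn)$}

Let $\fn$ be a non-degenerate net. We view its members as alternating forms on $W:=V^\vee$. By \cite[Proposition 6.3]{KT26}, the map $\P(\fn)\to\P(W)$, $a\mapsto\Ker a$, is injective, and its image spans $\P(W)$. By \cite[Proposition 6.7]{KT26}, $\Sigma(\fn)$ is a local complete intersection of dimension $3$ and degree $22$ with $\omega\simeq\cO(-1)$. These schemes form a flat family over a smooth irreducible $\Z$-scheme, and the general complex member is a smooth prime Fano threefold \cite{Muk89}, \cite{BKM26b}. Hence $\Sigma(\fn)$ is connected and $h^0(\cO(1))\geq14$.

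\begin{prop}\label{p 12 normal}
The singular locus of $\Sigma(\fn)$ is empty, a point, or a rational curve. In particular, $|\cO(1)|$ embeds $\Sigma(\fn)$ as a variety of genus $12$.
\end{prop}

\begin{proof}
Let $J$ be the set of linear maps $j\colon\fn\to W$ whose image is isotropic for $\fn$ and which satisfy $a(ja',-)=a'(ja,-)$ for all $a,a'\in\fn$. For $j_1,j_2\in J$, the trilinear form
\[
\Phi(a,a',a''):=a(j_1a',j_2a'')
\]
is symmetric. It follows that $j_1+j_2$ has isotropic image, so $J$ is a vector space. Every nonzero $j\in J$ is injective. Indeed, if $ja=0$ with $a\neq0$, then $j(\fn)=\Ker a$. So $\dim\Ker j=2$, and all nonzero members of $\Ker j$ have the same kernel, which is absurd.

View a point of $\Sigma(\fn)$ as an isotropic subspace $\la u_1,u_2,u_3\ra\subset W$. It is singular if and only if a nonzero tensor $a_1\otimes u_2\wedge u_3+a_2\otimes u_3\wedge u_1+a_3\otimes u_1\wedge u_2$ kills the differential of the equations. This means that $a_i(u_l,-)=a_l(u_i,-)$ for all $i,l$. If the $a_i$ are dependent, then we may assume that $a_3=0$. Then $u_3\in\Ker a_1\cap\Ker a_2$, so we may also assume that $a_2=0$. Now $u_2,u_3\in\Ker a_1$, which is absurd. Hence $a_i\mapsto u_i$ defines an element of $J$, and the singular locus is the image of $\P(J)$.

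Suppose that $\dim J\geq3$, and take a three-dimensional subspace $J'\subset J$. The kernel of $J'\otimes\fn\to W$ has dimension at least two, so it contains a tensor of rank two. This is a relation $j_1a_1+j_2a_2=0$. In any nonzero relation of this form, $a_1$ and $a_2$ are independent and lie in the radical of $\Phi$. Set $W':=j_1(\fn)+j_2(\fn)$. We have $\dim W'\geq4$, since every pencil of square matrices has a singular member. If $\Phi=0$, then $W'$ is maximal isotropic for every nonzero $a\in\fn$. It then contains every $\Ker a$, which is absurd. If $\Phi\neq0$, then its radical is $\la a_1,a_2\ra$, and the relation is unique up to scalar. Then $W'$ is a five-dimensional isotropic subspace for $a_1$, which is again absurd.

Thus $\dim J\leq2$, and $\Sigma(\fn)$ is normal and integral. The last claim follows from adjunction and $h^0(\cO(1))\geq14$.
\end{proof}

\begin{prop}\label{p 12 smooth}
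$\Sigma(\fn)$ is BN-general if and only if it is smooth. In this case, the degree of every surface in it is divisible by $22$.
\end{prop}

\begin{proof}
If $\Sigma(\fn)$ is smooth, then $b_2=1$ by smooth proper base change. As $H^3=22$ is cube-free, every divisor is numerically an integral multiple of $H$. This proves the last claim and BN-generality.

Suppose that $\Sigma(\fn)$ is singular and BN-general. Use a nonzero $j\in J$ to write $W=\fn\oplus W_4$. The net is then given by a symmetric bilinear map $m\colon\fn\times\fn\to W_4^\vee$ and a linear map $P\colon\wedge^2W_4\to\fn^\vee$. Such pairs form an affine space over $\Z$. Non-degeneracy and the existence of a BN-general smooth curve section are open conditions. By Theorem \ref{t BN}, we may therefore assume that $k=\mathbb C$ and that $(m,P)$ is general.

A general pencil of conics has four base points. So $m=\sum_{i=1}^4p_i^2\otimes b_i^\vee$ for some $p_i\in\fn^\vee$ and a basis $b_i$ of $W_4$. In the chart $\Hom(\fn,W_4)$ around the singular point, the linear parts of the nine equations have rank $8$, and their kernel consists of the maps $\sum c_i\,p_i\otimes b_i$. On this kernel, the equation without linear part restricts to
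\[
\textstyle\sum_{i<l}\det\big(P(b_i\wedge b_l),p_i,p_l\big)\,c_ic_l,
\]
which is non-degenerate for general $P$. By Proposition \ref{p 12 normal}, the singular locus is a single node. Moreover, $\Pic\Sigma(\fn)=\Z H$, since the Picard group is preserved by smoothing \cite{JR11}.

By \cite[Theorem 1.2]{Pro16}, such a threefold has a small resolution which is the blowup of $\P^3$ or of a smooth quadric along a smooth rational quintic curve, or which is a del Pezzo fibration over $\P^1$ of degree $6$ or $5$. We obtain a divisor with $h^0\geq a$ and degree $d$, where $(a,d)=(4,11),(5,13),(2,6)$ or $(2,5)$. In each case $d<\beta_{12}(a)$, contradicting Lemma \ref{l degree}(3).
\end{proof}

\section{Genus $8$, $9$, $10$ and $12$}\label{s main}

Let $(r,s)$ be as in \eqref{e rs}. A \emph{Mukai sheaf} on a BN-general variety of genus $g$ is an admissible pair $(E,V)$ of type $(r,s)$ with $\det E=H$ and with no critical subsheaf of type $(-)$. On a curve we call it a \emph{Mukai bundle}. In that case $V=H^0(E)$ by Proposition \ref{p types}.

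\subsection{Mukai bundles on curves}\label{ss curves}
Let $C$ be a BN-general curve. For $A\in W_C(r,s)$, set $B:=K_C-A$. By BN-generality, $h^0(A)=r$, $h^0(B)=s$, and both bundles are globally generated. Let $G_A$ be the cokernel of $A^{-1}\to H^0(A)^\vee\otimes\cO_C$. The next lemma allows $g=6$.

\begin{lem}\label{l bundles}
\begin{enumerate}
\item Every proper subbundle $F$ of a Mukai bundle with $h^0(F)>\rank F$ has $h^0(F)=r$ and is isomorphic to some $G_A$.
\item Fix $A$. The Mukai bundles are exactly the non-split extensions
\[
0\to G_A\to E\to B\to0
\]
in which all sections of $B$ lift.
\item The morphism $\varphi\colon C\to\Gr(V,r)$ given by a Mukai bundle satisfies \eqref{e tangent}.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The bundle $F$ contains a critical subbundle of type $(+)$, and so equals it. The map $\wedge^{r-1}H^0(F)\to H^0(A)$ is injective, hence bijective. Thus $F$ is globally generated, and $F\simeq G_A$.

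(2) Such an extension is admissible. A subbundle of type $(-)$ cannot lie in $G_A$, as $s\geq3$. It would therefore map isomorphically onto $B$, which has the same degree, and split the extension.

Conversely, let $E$ be a Mukai bundle. Then $\Hom(G_A,E)$ is the kernel of $H^0(A)\otimes V\to H^0(E\otimes A)$. The source has dimension $r^2+g$, whereas $\chi(E\otimes A)=r^2+g-2$. By Serre duality, there is a nonzero map $G_A\to E$ or $E\to B$. Apply (1) to the saturation of the image in the first case, and to the kernel in the second. Comparing degrees, we get an extension as claimed.

(3) Suppose that the intersection contains $0\neq w\in\wedge^rV^\vee$. Let $\omega$ be $w$ if $r=2$, and a nonzero contraction of $w$ if $r=3$. Then $\omega$ is an alternating form, of rank $2j$ say, for which every $\cK_x$ is isotropic. We have $j<s$, since $\omega$ is degenerate when $r=s=3$. The space $\Ker\omega$ has dimension $r+s-2j$ and generates a subsheaf of rank at most $r-j$. By (1), $j=1$ and $r+s-2\leq r$, which is absurd.
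\end{proof}

In the rest of this section, $g\in\{8,9,10,12\}$.

\begin{prop}\label{p curve}
Let $E$ be a Mukai bundle on $C$. Then there is a unique Mukai variety $\Sigma\subset\Gr(V,r)$ containing $\varphi(C)$, and $\varphi$ realises $C$ as a linear section of $\Sigma$.
\end{prop}

\begin{proof}
\emph{Step 1: the forms.} For $g=8$, set $\Sigma:=\Gr(V,2)$. Let $r=3$. Then $h^0(\wedge^2E)=h^1(E)$ equals $14$ for $g=9$ and $18$ for $g=12$. So the kernel of $\wedge^2V\to H^0(\wedge^2E)$ has dimension at least $1$ or $3$, respectively. A bivector of rank $2j\leq4$ in the kernel would give $2j$ sections generating a subsheaf of rank at most $j$, contrary to Lemma \ref{l bundles}(1). By Subsection \ref{ss mukai}, the kernel is spanned by a bivector of rank $6$, or is a non-degenerate net. Let $\Sigma$ be its zero locus.

Let $g=10$. Proposition \ref{p types} gives $h^0(\varphi^*\cK^\vee)=7$, so $h^0(\varphi^*\cK(1))=h^1(\varphi^*\cK^\vee)=34<35$. Hence a nonzero trivector $\tau$ vanishes on $C$. It is enough to show that any such $\tau$ is non-degenerate. By \cite[Theorem 2.1]{CH88}, as recorded in \cite[Proposition 5.3]{KT26}, a degenerate trivector is one of the following in a suitable basis $f_1,\dots,f_7$:
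\begin{gather*}
123,\quad123+145,\quad123+456,\quad123+145+167,\quad123+456+147,\\
162+243+135,\quad152+174+163+243,\quad146+157+245+367.
\end{gather*}
Each of the first seven has two independent contractions $f_1\wedge f_i$ and $f_1\wedge f_l$. Then three sections generate a line bundle, which is impossible. The last has the contractions $x_1(46+57)+x_2\,45+x_3\,67$, which are decomposable along the conic $x_1^2=x_2x_3$. This gives a family of line subbundles of degree $6$ over $\P^1$. They are all isomorphic to one $A$, so there is an injection $A^{\oplus2}\to E$. It degenerates somewhere, because $\deg E=18$. Hence some copy of $A$ is not saturated, contradicting Lemma \ref{l bundles}(1).

\emph{Step 2: reduction.} Set $\Gamma:=\varphi(C)$ and $\Lambda:=\la\Gamma\ra$. If $\lambda(\wedge^rU)=0$, then $U$ generates a subbundle $G_A$ of rank $r-1$. Thus $(\star)_x$ holds for all $x\in\Gamma$, and
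\begin{equation}\label{e T}
1\leq\dim T_x(\Gr(V,r)\cap\Lambda)\leq\dim\Lambda-(g-3)\leq2.
\end{equation}
In particular, $\dim\Lambda\geq g-2$. If $\varphi$ were not birational, then it would be a double cover of a curve of geometric genus at most one, and $C$ would have a $g^1_4$. Hence $\varphi$ is birational.

It suffices to find $\dim\Sigma-1$ sections of $\cO_\Sigma(1)$ which vanish on $\Gamma$ and cut it out at its generic point. Indeed, $\deg\Gamma=\deg\Sigma$, so B\'ezout's inequality \cite[Example 12.3.1]{Ful98} shows that their zero scheme has no other component. Being Cohen--Macaulay, it equals $\Gamma$. Its arithmetic genus is $g$, so $C\simeq\Gamma$. For $g=12$, the threefold $\Sigma$ is then smooth by Theorem \ref{t BN} and Proposition \ref{p 12 smooth}.

Such sections exist if the tangent space in \eqref{e T} is a line for some $x$. Assume that it is always a plane. Then $C=\Gamma$ is canonically embedded in $\Lambda$, and \eqref{e c1} gives $\deg N=-8(g-1)(g-3)/g$. This is not an integer for $g=9,10$.

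\emph{Step 3: $g=8$.} The kernel of $\wedge^2\cK|_C\to N$ is a line bundle of degree $-42+35=-7$. Its fibre at $x$ is spanned by a bivector of rank $4$, which determines $\cK_x$. So a line bundle of degree $7$ maps $C$ injectively to a projective space. This is impossible, as it has at most two sections.

\emph{Step 4: $g=12$.} Set $\cF:=(\mathcal I_{C/\Sigma}/\mathcal I^2_{C/\Sigma})(1)$. By Proposition \ref{p 12 normal} and adjunction, it has rank two and degree zero. Let $\cF'$ be the subsheaf generated by $\Ker\lambda$. The threefold $\Sigma$ is cut out in $\Gr(V,3)$ by $\fn\wedge V\subset\Ker\lambda$. Hence $\cF/\cF'\simeq\cN^\vee_{C/\Lambda}(1)/N$, which is a line bundle of degree $-66+66=0$. Thus $\cF'$ is globally generated of rank one and degree zero, so $\cF'\simeq\cO_C$. It follows that $\Sigma$ is smooth along $C$, and so is some $D_2\in|\cO_\Sigma(1)|$ containing $C$. Let $Y$ be the only component of $D_2$ meeting $C$. Then $Y\cdot C=22$.

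As $h^0(\cO_\Sigma(1))=14$, there is another member $D_1\supset C$. If its image in $\cF/\cF'$ is nonzero, then we are done by Step 2. Otherwise we may assume that $D_1$ is singular along $C$. Then $Y\subset D_1$, since $\deg Y<2\deg C$. Any other component of $D_1$ has degree less than $22$. If it contained $C$, then it would not lie in $D_2$, and cutting it by $D_2$ would give a contradiction. Since $Y$ is smooth along $C$, we get $D_1\geq2Y$. Hence $22=D_1\cdot C\geq44$, which is absurd.
\end{proof}

\begin{prop}\label{p unique}
Any two Mukai bundles on $C$ are isomorphic.
\end{prop}

\begin{proof}
Otherwise, Lemma \ref{l bundles}(2) gives a family of Mukai bundles over $\P^1$:
\[
0\to G_A\boxtimes\cO(1)\to\mathcal E\to B\boxtimes\cO\to0.
\]
Its direct image $\mathcal V$ on $\P^1$ has slope $r/(r+s)$, and $\det\mathcal E=K_C\boxtimes\cO(r-1)$. Proposition \ref{p curve} gives a family of Mukai varieties in $\Gr(\mathcal V,r)$. Let $\mathcal I$ be the bundle of their quadratic equations. Restriction identifies these with the quadrics through $C$, so $\mathcal I$ is a sum of copies of $\cO(2r-2)$.

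The Mukai varieties in $\Gr(V,r)$ are parametrised by a variety $M$, which is a point or an open subset of the complement of a hypersurface in a Grassmannian. Hence $\Pic M$ is finite. The quadratic equations form a $\GL(V)$-equivariant bundle on $M$, on which scalars act with weight $2r$. Linearisations of $\cO_M$ differ by characters, so a power of the determinant of this bundle is equivariantly a power of $\det V$. Therefore $\mathcal I$ has slope $2r\cdot r/(r+s)$. Comparing the two values gives $rs=r+s$, which is false.
\end{proof}

\subsection{Mukai sheaves on surfaces}\label{ss surfaces}
Let $S$ be a BN-general surface which is not a cone.

\begin{lem}\label{l restrict}
A Mukai sheaf $E$ on $S$ realises $S$ as a linear section of a Mukai variety $\Sigma\subset\Gr(V,r)$. It restricts to a Mukai bundle on every smooth hyperplane section.
\end{lem}

\begin{proof}
Let $C$ be a smooth hyperplane section along which $V$ generates $E$. We make two observations. First, a wedge of $r-1$ sections which vanishes on $C$ gives a section of $E^\vee$, and so vanishes on $S$. Second, suppose that $V'\subset V$ has dimension greater than $r$ and generates a sheaf of rank less than $r$ on $C$. Then the same holds on $S$. Indeed, all wedges of $r$ elements of $V'$ are constant multiples of the equation of $C$. If one of them were nonzero, then Cramer's rule would give $\dim V'=r$.

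It follows that $V\to H^0(E|_C)$ is injective, that $E|_C$ has no trivial quotient, and that it has no subbundle of type $(-)$. So $E|_C$ is a Mukai bundle. Let $\Sigma$ be as in Proposition \ref{p curve}. The forms defining $\Sigma$ vanish on $C$. Dividing them by the equation of $C$ gives sections of $E^\vee$ if $r=3$, and of $\Ker(V\otimes\cO_S\to E)$ if $g=10$. These sheaves have no sections, so $S$ maps rationally to $\Sigma$, by linear forms. By Lemmas \ref{l bundles}(3) and \ref{l extend}, $S$ is a linear section. Then $E\simeq\cQ|_S$ is globally generated, and the argument applies to every smooth $C$.
\end{proof}

\begin{lem}\label{l flip}
Suppose that $H=A+B$ on $S$, with $h^0(A)=r$ and $h^0(B)=s$.
\begin{enumerate}
\item $\cA:=\cO_S(A)$ is globally generated and $H^1(\cA)=0$.
\item If $\dim T_yS\leq4$ for all $y\in S$, then $S$ has a Mukai sheaf.
\end{enumerate}
\end{lem}

\begin{proof}
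Since $\beta_g(r)+\beta_g(s)=2g-2$, Lemma \ref{l degree}(3) shows that $d:=\deg A=g-1+r-s$, and that $|A|$ and $|B|$ have no fixed component.

(1) Let $\cA'\subset\cA$ be generated by the global sections. It suffices to show that $H^1(\cA')=0$. Otherwise, Serre duality gives a non-split extension of $\cA'$ by $\cO_S$. Its double dual underlies an admissible pair of type $(2,r-1)$ with determinant $A$. By Lemma \ref{l filt}, either $r\geq2r-1$ or $d\geq2\beta_g(2)=g+2$. Both are false.

(2) Being Gorenstein of embedding codimension at most two, $S$ is a local complete intersection. Let $D\in|A|$ be general. It is reduced, and by (1) and Serre duality it is connected of arithmetic genus $r-1$.

We claim that $D$ has embedding dimension at most three. By Proposition \ref{p mult}(1), we may assume that $q(S)\leq1$. If $D$ is reducible, then it is composed with a pencil, which is irrational because $d<g+2$. Then $D$ consists of $r$ fibres of an elliptic pencil, so $r$ divides $d$ and hence $r=2$. In every case the $\delta$-invariant of $D$ is at most two, and the claim follows. Thus $D$ is smoothable. As $H^1(\cO_D(1))\subset H^2(\cO_S(B))=0$, it is a flat limit of smooth curves in $\P^g$.

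Set $\cB:=\cO_S(B)=\mathcal I_{D/S}(H)$, and write $\cN^\vee$ for conormal sheaves. We have exact sequences
\begin{gather*}
0\to\cB\to\cA\otimes\cB\to\omega_D\otimes\cN^\vee_{D/S}(H)\to0,\\
0\to\omega_D\otimes\cN^\vee_{S/\P^g}\to\omega_D\otimes\cN^\vee_{D/\P^g}\to\omega_D\otimes\cN^\vee_{D/S}\to0.
\end{gather*}
Here $\cN^\vee_{S/\P^g}$ is locally free. By semicontinuity, $\chi(\omega_D\otimes\cN^\vee_{D/\P^g}(H))$ is at least its value for the nearby smooth curves. Since $K_S=0$, this gives $\chi(\omega_D\otimes\cN^\vee_{D/S}(H))\geq\chi(\cO_D(H))$. As $H^2(\cA\otimes\cB)=0$, we obtain
\[
h^0(\cA\otimes\cB)\geq\chi(\cO_S(H))=g+1.
\]
The sheaf $\cA$ is Cohen--Macaulay, and the higher Tor sheaves of $\cA$ and $\cB$ have finite support. So Serre duality gives $\Ext^2(\cB,\cA^\vee)\simeq H^0(\cA\otimes\cB)^\vee$.

Define $\cG$ by $0\to\cA^\vee\to H^0(\cA)^\vee\otimes\cO_S\to\cG\to0$. It is reflexive by (1), and $H^1(\cG)=0$ by Serre duality. In the exact sequence
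\[
\Ext^1(\cB,\cG)\to\Ext^2(\cB,\cA^\vee)\to\Ext^2(\cB,\cO_S)^{\oplus r},
\]
the last term has dimension $rs=g$. Hence there is a non-split extension $0\to\cG\to E\to\cB\to0$. It is admissible of type $(r,s)$. A critical subsheaf of type $(-)$ would be reflexive of the same degree as $\cB$, and would not lie in $\cG$. It would split the extension. Thus $E$ is a Mukai sheaf.
\end{proof}

\begin{prop}\label{p exist}
If $k$ is uncountable, then $S$ has a Mukai sheaf.
\end{prop}

\begin{proof}
Suppose not. Apply Lemma \ref{l LM} to a smooth hyperplane section $C$ and an element of $W_C(r,s)$. The resulting sheaf has a subsheaf of type $(-)$, which gives a decomposition as in Lemma \ref{l flip}. By that lemma and Proposition \ref{p mult}, $q(S)\leq1$ and $S$ has a point $y$ of multiplicity $5$. Let $C'\to C_y$ be as in Proposition \ref{p mult}(2). Then $W':=W_{C'}(r,r+s-5)$ has expected dimension $r(5-r)-5=1$.

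Take $A'\in W'$ and an $r$-dimensional subspace $U\subset H^0(A')$. By \eqref{e FU}, $h^1(F_U)=s$. The same inequality for $A'(-p)$ shows that $U$ has no base point $p$. Let $(E,V)$ be given by Lemma \ref{l LM}, so that $U^\vee\otimes\cO_S\to E$ degenerates exactly along $C_y$. Let $F\subset E$ be critical of type $(-)$, and set $A:=H-\det F$. A nonzero element of $U^\vee\cap V_F$ would vanish along a curve of degree less than $\deg C_y$, which is impossible as $C_y$ is integral. Hence $U^\vee\simeq V/V_F$.

At a general point of $C_y$, the maps from $U^\vee$ to the fibres of $E$ and of $E/F$ therefore have the same one-dimensional kernel. In other words, $U$ and $|A|$ define the same map on $C_y$. Both are free outside $y$, by Lemma \ref{l flip}(1). So $A'$ is the pull-back of a line bundle on $\wt S$, up to a divisor supported over $y$.

Thus $W'$ lies in countably many cosets of the image $P$ of $\Pic^0\wt S$ in $\Pic^0C'$, where $\dim P\leq1$. Hence $W'$ is a curve whose components are cosets of $P$. It has degree zero on the pull-back of an ample divisor from $\Pic^0C'/P\neq0$. This contradicts the fact that its class is a positive multiple of a power of $\theta$.
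\end{proof}

\subsection{Linear section theorem for $g\in\{8,9,10,12\}$}

\begin{thm}\label{t 8-12}
Let $X$ be a BN-general variety of genus $g\in\{8,9,10,12\}$ and dimension at least two which is not a cone. Then $X$ is a linear section of a Mukai variety $\Sigma\subset\Gr(V,r)$, and $\cQ$ restricts to the Mukai bundle on a curve section.
\end{thm}

\begin{proof}
The hypotheses are preserved by extending $k$ (Theorem \ref{t BN}), and the conclusion descends by specialisation. So we may assume that $k$ is uncountable. Let $C$ be a general curve section. For general $t$, the surface $S_t$ is BN-general and is not a cone (Lemma \ref{l cone}). By Proposition \ref{p exist} and Lemma \ref{l restrict}, it is a linear section of a Mukai variety, and the induced embedding of $C$ is given by a Mukai bundle. By Propositions \ref{p curve} and \ref{p unique}, we may take the same $\Sigma$ and the same embedding of $C$ for all these $t$. We conclude by Lemmas \ref{l bundles}(3) and \ref{l extend}.
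\end{proof}

\section{Genus $6$ and $7$}\label{s 67}

Let $X$ be a BN-general variety with a smooth curve section $C$. We use the notation of Lemma \ref{l extend}, and let $u$ be the equation of $C$ in $S_t$. For an alternating $5\times5$ matrix $M$, let $\Pf(M)$ be the vector of its signed Pfaffians, so that $M\Pf(M)=0$.

\subsection{Genus $6$}

\begin{thm}\label{t 6}
If $g=6$, then $X$ is as in Theorem \ref{t main}(3)(a).
\end{thm}

\begin{proof}
The extensions in Lemma \ref{l bundles}(2) are classified by the dua of the cokernel of $\Sym^2H^0(B)\to H^0(2B)$. The two spaces have dimensions $6$ and $7$, so $C$ has a Mukai bundle. It gives an alternating matrix $M\colon L\to\wedge^2V^\vee$ of linear forms.

The five Pfaffians are linearly independent. Otherwise, for some four-dimensional $V'\subset V$, the image of $L$ in $\wedge^2V'^\vee$ would be isotropic for the Pl\"ucker quadric. Its annihilator would contain a line of decomposable bivectors. Then three sections would generate a line bundle, which is impossible. Hence the Pfaffians and one more quadric generate the ideal of $C$.

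Lift $\Pf(M)$ to a vector $\Pf(M)+uf+u^2c$ of equations of $S_t$. Multiplying by $M$ shows that $f\in H^0(C,\varphi^*\cK(1))$. This space has dimension $h^0(\varphi^*\cK^\vee)+5\leq10$, by Proposition \ref{p types}. The map $w\mapsto M\wedge w$ from $\wedge^2V^\vee$ to it is injective by Lemma \ref{l bundles}(3). Hence $f=M\wedge w$ for some $w$, and $\Pf(M+uw)=u^2c'$ on $S_t$ for a constant vector $c'$. Multiplying by $M+uw$ gives $Mc'=0$. So the section $c'\in V$ vanishes on $C$, and $c'=0$.

By Lemma \ref{l extend}(1), $M$ extends to a matrix whose Pfaffians vanish on $X$. We lift the sixth quadric and apply Nakayama's lemma.
\end{proof}

\subsection{Genus $7$}\label{ss 7}
We recall some facts from \cite{Muk95}; see also \cite[Subsection 8.1]{KT26}. A curve of genus $7$ without a $g^1_4$ is a linear section of $\Sigma:=\Sigma_7$. In coordinates $(x_0,M,y)\in k\oplus\wedge^2k^5\oplus k^5$, the equations of $\Sigma$ are
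\begin{equation}\label{e spinor}
x_0y-\Pf(M)=0,\qquad My=0.
\end{equation}
They define a $\mathrm{Spin}_{10}$-equivariant quadratic map $\gamma\colon k^{16}\to k^{10}$, whose values are isotropic for the non-degenerate invariant quadratic form. The two halves of \eqref{e spinor} represent the two orbits of maximal isotropic subspaces. We have $K_\Sigma=-8H$. The bundle $\cQ:=\cN^\vee_{\Sigma/\P^{15}}(2)$ has determinant $\cO(2)$ and fits into $0\to\cQ^\vee\to\cO^{\oplus10}\to\cQ\to0$.

\begin{thm}\label{t 7}
If $g=7$ and $X$ is not a cone, then $X$ is a linear section of $\Sigma_7$.
\end{thm}

\begin{proof}
Write $C=\Sigma\cap\P(L)$. The ten quadrics are independent on $L$. We first check \eqref{e tangent}. If $w\neq0$ lies in the intersection, then $\gamma(l+w)=\gamma(l)+\gamma(w)$ for all $l\in L$. So $\gamma(w)$ is orthogonal to $\gamma(L)$, which spans $k^{10}$. Hence $w\in\wh\Sigma$ and $L\subset\wh T_w\Sigma$. By homogeneity we may assume that $\wh T_w\Sigma=\{y=0\}$. Five of the quadrics vanish there, which is absurd.

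Next we show that $H^i(\Sigma,\cQ(-i))=0$ for $1\leq i\leq9$. The projective bundle whose tautological bundle pushes forward to $\cQ$ is a fibration in quadrics $Q^6$ over $Q^8$. Hence $H^\bullet(\cQ)=H^\bullet(Q^8,\cO(1))$, and $\cQ(-i)$ is acyclic for $1\leq i\leq5$. Then $\cQ^\vee(-i)$ is acyclic for $0\leq i\leq5$, and Serre duality gives the cases $i=6,7,8$. The dual projective bundle is a $\P^4$-bundle over the other spinor variety $\Sigma'$. Hence $H^9(\cQ(-9))^\vee=H^1(\cQ^\vee(1))=H^1(\Sigma',\cO(1))=0$.

The Koszul complex now shows that $k^{10}\to H^0(\cQ|_C)$ is surjective. It is injective, as no quadric in $\P(L)$ is singular along $C$. For the normal bundle $\cN_C=\cQ^\vee(2)|_C$, we get
\[
h^0(\cN_C(-1))=h^1(\cQ|_C)=16,\qquad H^0(\cN_C(-j))=0\quad(j\geq2).
\]
By \eqref{e tangent}, the natural map $k^{16}\to H^0(\cN_C(-1))$ is bijective. View $\wh S_t$ as a graded deformation of $\wh C$ over $k[u]$. To first order it agrees with $\{\gamma(l+uw)=0\}$ for some $w\in k^{16}$. A difference at order $j\geq2$ would lie in $H^0(\cN_C(-j))$, so the two coincide. We conclude by Lemma \ref{l extend}.
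\end{proof}

\section{The genus bound}\label{s bound}

\begin{thm}\label{t bound}
Every BN-general threefold of genus $g=11$ or $g\geq13$ is a cone.
\end{thm}

Throughout this section, $X$ is a counterexample with $g$ minimal. It is an intersection of quadrics. A general hyperplane section $S$ is BN-general and is not a cone. By Proposition \ref{p mult}, $q(S)\leq1$ and $\dim T_yS\leq5$ for all $y\in S$.

\begin{lem}\label{l project}
Let $x\in X$ be a general point and let $e\in\{1,2\}$. Let $H=A+B$, and take subspaces $P\subset H^0(A)$ and $Q\subset H^0(B)$ of dimensions $a,b\geq2$. If $P\cdot Q$ vanishes to order at least $e$ at $x$, then $ab\leq g-2e$.
\end{lem}

\begin{proof}
Restrict to a smooth curve section $C\ni x$. We get a line bundle $A'$ with $h^0(A')\geq a$ and $h^1(A'+ex)\geq b$. Set $i:=h^0(A'+ex)-h^0(A')$. Since $C$ is BN-general, Riemann--Roch gives
\[
g\geq ab+\max\{(e-i)a,\ ib\}.
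\]
The maximum is at least $2e$ unless $e=2$ and $a,b\leq3$. In that case, either $ab\leq6\leq g-4$, or $ab=9$ and $g\geq12$, so that $g\geq13$.
\end{proof}

\subsection{Projection from a line}

\begin{prop}\label{p lines}
$X$ is not covered by lines.
\end{prop}

\begin{proof}
Suppose that a complete irreducible surface $T$ of lines covers $X$.

\emph{The general line of $T$ does not meet a given rational curve $\Gamma\subset X$.} Otherwise, as $X$ is not a cone, the lines through a general $z\in\Gamma$ sweep out a surface $D\subset T_zX$, and $h^0(D)\geq2$. Since $\dim T_zX\leq6$, we get $h^0(D)h^0(H-D)\geq2(g-5)>g$, which is absurd.

\emph{A general hyperplane contains a line of $T$.} Otherwise, the dual of the tautological subbundle on the normalisation of $T$ is an extension of an ample line bundle by $\cO$. In characteristic zero it splits by Mumford's vanishing theorem. In characteristic $p$ it splits after a Frobenius pull-back, by the lemma of Enriques--Severi--Zariski. In both cases we obtain a point lying on all lines of $T$, which is absurd.

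Hence, for a general $\ell\in T$, a general hyperplane section $S\supset\ell$ is a general hyperplane section of $X$. By \eqref{e pg}, it has at most two non-rational points. As $S$ varies, these sweep out lines or a conic. So $\ell$ avoids them.

Let $S^+\to S$ be the minimal resolution of the rational double points, and let $M$ be the moving part of the system of hyperplanes through $\ell$ on $S^+$. It is a Cartier divisor with $h^0(M)=g-1$. The projection from $\ell$ is birational on $S$, because $S$ is an intersection of quadrics and is not covered by lines. So a general $C'\in|M|$ is integral, and $H^0(M)\to H^0(\omega_{C'})$ is surjective. By Subsection \ref{ss notation}(5) and Lemma \ref{l smooth}, $|M|$ is free and the image $S'$ is a surface of genus $g-2$. It is not a cone, since $q(S')\leq1$. Therefore the projection from $\ell$ maps $X$ birationally onto a threefold $X'$ of genus $g-2$. It is BN-general by Lemma \ref{l project} with $e=1$.

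Suppose that $X'$ is a cone. Its vertex corresponds to a plane $\Pi\supset\ell$. The images of the general lines of $T$ pass through the vertex, since $S'$ is not covered by lines. So these lines meet $X\cap\Pi$. We have $\Pi\not\subset X$, as $X$ is not covered by planes. Hence $X\cap\Pi$ is contained in a union of two lines, and we contradict the first claim or the fact that $X$ is not a cone.

By the minimality of $g$ and Theorem \ref{t 8-12}, $g-2\in\{9,12\}$ and $X'$ is a linear section of $\Sigma_{g-2}$. The image of a general hyperplane section of $X$ is a surface of degree $2g-3$, which is $19$ or $25$. But surfaces in $\Sigma_9$ have even degree, and those in $\Sigma_{12}$ have degree divisible by $22$.
\end{proof}

\subsection{Projection from a tangent space}
Let $Y\to X$ be the blowup of a general point $x$, with exceptional plane $E$. Set $g':=g-4$. Since $X$ is an intersection of quadrics and contains no line through $x$, the divisor $-K_Y=H-2E$ is free. We have $(-K_Y)^3=2g'-2$ and $h^0(-K_Y)=g'+2$. Let $X'\subset\P^{g'+1}$ be the image of $Y$, with hyperplane class $H'$.

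\begin{lem}\label{l veronese}
$X'$ is a BN-general threefold of genus $g'$ which is not a cone. The image $E'$ of $E$ is a Veronese surface spanning a $\P^5$.
\end{lem}

\begin{proof}
If $Y\to X'$ is not birational, then $X'$ is a rational normal scroll of degree $g'-1$. This gives $a=2$ and $b=g'-1$ in Lemma \ref{l project}, which is impossible. So $X'$ has genus $g'$ by Subsection \ref{ss notation}(5) and Lemma \ref{l smooth}, and it is BN-general by Lemma \ref{l project}.

The surface $E'$ has degree $4$, and the curve sections of $X'$ have no $g^1_4$. By Lemma \ref{l degree}(1), $h^0(H'-E')=g'-4$. Thus $E'$ spans a $\P^5$. If $X'$ had a vertex, then $X'$ would be the join of this vertex and $E'$, which spans at most a $\P^6$.
\end{proof}

By minimality, $g'\in\{7,9,10,12\}$, and $X'$ is a linear section of $\Sigma_{g'}$. Neither $\Sigma_{10}$ nor $\Sigma_{12}$ contains a surface of degree $4$. Hence $g'=7$ or $g'=9$.

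\begin{lem}\label{l special}
There is a decomposition $H'=A'+B'$ with the following invariants.
\[
\begin{array}{c|cc|cc}
g'&h^0(A')&\deg A'&h^0(B')&\deg B'\\\hline
7&2&5&3&7\\
9&3&8&3&8
\end{array}
\]
\end{lem}

\begin{proof}
Let $g'=9$. On $E\simeq\P^2$ we have $0\to\cQ^\vee\to V\otimes\cO\to\cQ\to0$. Thus $c_1(\cQ|_E)=2$ and $\mathrm{ch}_2(\cQ|_E)=0$. With twists by $\cO_{\P^2}(1)$, we have $h^1(\cQ|_E)=h^0(\cQ|_E(-3))=0$. Riemann--Roch gives $h^0(\cQ|_E)=6$ and $h^0(\cQ|_E(-1))\geq1$. So either a nonzero element of $V$ vanishes on $E$, or a three-dimensional subspace $U_0\subset V$ generates a sheaf of rank one on $E$.

Consider the $U\in\Gr(3,V)$ which contain that element, or which meet $U_0$ in dimension at least two. They form a projective variety of dimension at least five, and $\wedge^3U$ vanishes on $E'$. Since $h^0(H'-E')=5$, some $\wedge^3U$ vanishes on $X'$. Now Proposition \ref{p types} and Lemma \ref{l degree}(3) give the decomposition.

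Let $g'=7$, and set $D:=\Sigma_7\cap\la E'\ra=X'\cap\la E'\ra$, which has dimension two. The six quadrics through a Veronese surface are algebraically independent. So $\gamma$ maps $\la E'\ra$ into an isotropic linear subspace. We may therefore assume that one half of \eqref{e spinor} vanishes identically on $\la E'\ra$.

Suppose that it is the first half. Then $x_0My=0$ and $My\neq0$, so $x_0=0$ and $\Pf(M)=0$. Hence $M$ takes values in some $e_1\wedge k^5$ or $\wedge^2k^3$. In both cases $\{My=0\}$ has codimension at most two, which is absurd.

Thus $My=0$ on $\la E'\ra$. If $y\neq0$, then $\Pf(M)$ is proportional to $y$ over the function field, and so is $x_0y-\Pf(M)$. As the quadrics through $E'$ are irreducible, $D$ would be cut out by a single quadric, which is absurd. Hence $y=0$, and $D$ is a Pfaffian scheme of codimension three, so $\deg D=5$.

Set $A':=D$ and $B':=H'-D$. Then $h^0(B')\geq3$ and $\deg B'=7$. By Lemma \ref{l degree}(3), $|B'|$ has no fixed component and is not composed with a rational pencil. Lemma \ref{l degree}(2) gives $h^0(A')\geq2$. Both bounds are equalities by BN-generality.
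\end{proof}

\begin{proof}[Proof of Theorem \ref{t bound}]
By Lemma \ref{l degree}(3), $|A'|$ and $|B'|$ have no fixed component. Let $A$ and $B$ be the strict transforms on $X$ of general members. Then $H-A-B$ is effective, and $\operatorname{mult}_xA+\operatorname{mult}_xB\leq2$. If $x\notin A$, then $\deg A=\deg A'<\beta_g(h^0(A'))$, contradicting Lemma \ref{l degree}(3). The same argument applies to $B$. So both divisors have multiplicity one at $x$. In particular they are prime, since a reducible general member would consist of several fibres of a pencil, all with the same multiplicity.

Let $S$ be a general hyperplane section through $x$. It is BN-general by Theorem \ref{t BN}. The curve $D:=A|_S$ is integral, because the projection from $x$ does not contract $A$, and it is smooth at $x$. Consider
\[
0\to\cO_S\to\cO_S(D)\to\omega_D\to0.
\]
Since $D$ moves, it has positive arithmetic genus. Hence $\omega_D$, and so $\cO_S(D)$, has a section which does not vanish at $x$. All the sections coming from $|A'|$ vanish at $x$, so $h^0(A|_S)\geq h^0(A')+1$. The same holds for $B$. We get $3\cdot4\leq11$ if $g=11$, and $4\cdot4\leq13$ if $g=13$. This is a contradiction.
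\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{t main}]
The equivalence of (1) and (2) is Theorem \ref{t BN}.

Assume (1). If $n\geq3$, then a general threefold section is BN-general and is not a cone (Lemma \ref{l cone}). So $g\leq10$ or $g=12$ by Theorem \ref{t bound}. Now (3) follows from Theorems \ref{t 8-12}, \ref{t 6} and \ref{t 7}.

Assume (3). If $g\geq7$, then $\Sigma_g$ is BN-general by Subsection \ref{ss mukai} and Proposition \ref{p 12 smooth}, and Theorem \ref{t BN} gives (2). If $g=6$, then a smooth curve section is an intersection of quadrics. It is therefore neither trigonal nor a plane quintic, which gives (2).
\end{proof}

Corollary \ref{c main} follows, since a general curve section of such a threefold is a smooth canonical curve by adjunction.

\end{document}
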